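\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=22mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist{nosep}
\newcommand{\proofstep}[1]{\par\addvspace{3pt}\noindent\textit{#1}\quad}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}{Conjecture}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\tO}{\widetilde O}
\newcommand{\dd}{\bar\delta}
\numberwithin{equation}{section}

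\title[Exact clique decompositions via shattering]{Exact clique decompositions of random hypergraphs, via shattering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\delta_{k,r}$ be the minimum-codegree threshold for $K_r^{(k)}$-decompositions. Suppose that an $n$-vertex $k$-uniform hypergraph has minimum codegree at least $(\delta_{k,r}+\varepsilon)n$, and keep its edges independently with probability $p\ge n^{-(r-k)/(\binom rk-1)}\log^Cn$. We prove that, with high probability, all but $O(n^{k-1})$ of the surviving edges can be partitioned into copies of $K_r^{(k)}$. The codegree threshold, the power of $n$ and the order of the remainder are best possible. We also prove that $\delta_{k,r}$ is the larger of the thresholds for the fractional and the signed integer relaxations. The proof obtains absorbers from approximate decompositions through the Sauer--Shelah lemma.
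\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background and main result}
The problem of partitioning the edges of a complete graph into triangles was solved by Kirkman~\cite{Kirkman} in 1847 and has guided design theory ever since. Its general form asks for a \emph{$K_r^{(k)}$-decomposition} of a $k$-uniform hypergraph, or \emph{$k$-graph}, $G$: a family of complete $k$-graphs on $r$ vertices whose edge sets partition that of $G$. For this $G$ must be \emph{divisible}, meaning that $\binom{r-|S|}{k-|S|}$ divides the degree of every set $S$ with $|S|<k$. Large complete hosts have no other obstruction, by theorems of Wilson~\cite{Wilson} for graphs and Keevash~\cite{Keevash} in general.

The same holds for all sufficiently dense hosts. Write $\delta_{k-1}(G)$ for the \emph{minimum codegree}, the least degree of a $(k-1)$-set. The \emph{decomposition threshold} $\delta_{k,r}$ is the infimum of those $d$ for which every large divisible $n$-vertex $k$-graph with $\delta_{k-1}(G)\ge dn$ has a $K_r^{(k)}$-decomposition. It is less than one~\cite{GKLO,Keevash}, and Delcourt and Postle~\cite{DP26} recently proved that $\delta_{2,3}=3/4$.

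Much less is known for sparse hosts. A random graph is rarely divisible, so one asks for a packing of edge-disjoint cliques whose \emph{leave}, the set of uncovered edges, is no larger than divisibility requires. Yuster~\cite{Yuster} predicted that such a packing appears at about the density at which every edge lies in a clique.

\begin{conjecture}[cf.~\cite{Yuster,DKP}]\label{conj}
For each $r\ge3$ there is $C_r$ such that, for $p\ge C_rn^{-2/(r+1)}(\log n)^{1/(\binom r2-1)}$, with high probability $G(n,p)$ has a $K_r$-packing that leaves $O(n)$ edges.
\end{conjecture}

Delcourt, Kelly and Postle~\cite{DKP} obtained a linear leave for $p\ge n^{-1/3+o(1)}$ when $r=3$, and for $p\ge n^{-2/(2r+1)+o(1)}$ when $r\ge4$. Their bounds are governed by the density of absorbers of bounded size. For $k\ge3$, Keevash's theorem~\cite{Keevash} applies to typical hosts of density $n^{-\alpha}$ with $\alpha$ small. The fractional relaxation is much better understood. After work of Mahabaduge and Simkin~\cite{MS}, Joos and Smith~\cite{JS} found the correct power of $n$ for all $k$ and $r$. Tran~\cite{Tran} found the threshold up to a constant factor, for random subhypergraphs of every host above the fractional codegree threshold.

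We prove the analogue of Tran's theorem for actual decompositions, at the cost of a power of $\log n$. Let $G_p$ denote the random subhypergraph in which the edges of $G$ are kept independently with probability $p$, and put
\[
 m=\binom rk,\qquad p_0=n^{-(r-k)/(m-1)}.
\]

\begin{theorem}\label{thm:main}
For all integers $r>k\ge2$ and every $\varepsilon>0$ there is $C$ such that the following holds. Let $G$ be an $n$-vertex $k$-graph with $\delta_{k-1}(G)\ge(\delta_{k,r}+\varepsilon)n$, and let $p\ge p_0\log^Cn$. Then, with probability $1-n^{-\omega(1)}$, $G_p$ has a $K_r^{(k)}$-packing that leaves at most $Cn^{k-1}$ edges.
\end{theorem}

For $p=o(p_0)$ almost every edge of $G_p$ lies in no clique. For $p_0\le p\le1/2$ a positive proportion of the $(k-1)$-sets have degree not divisible by $r-k+1$, which forces a leave of order $n^{k-1}$. The case $G=K_n$ gives Conjecture~\ref{conj} up to the power of the logarithm; we do not obtain the conjectured power. For triangles the theorem applies to every graph of minimum degree at least $(3/4+\varepsilon)n$ once $p\ge n^{-1/2}\log^Cn$.

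Our method also identifies $\delta_{k,r}$. A decomposition is a $0$--$1$ weighting of the cliques that gives each edge total weight one. It has two linear relaxations: a \emph{fractional} decomposition allows nonnegative real weights, and a \emph{signed} decomposition allows arbitrary integer weights. As in~\cite{Tran}, let $\delta^*_{k,r}$ be the codegree threshold above which every large $k$-graph has a fractional decomposition. Let $\delta^{\Z}_{k,r}$ be the threshold above which every large divisible $k$-graph has a signed one.

\begin{theorem}\label{thm:threshold}
For all $r>k\ge2$ we have $\delta_{k,r}=\max\{\delta^*_{k,r},\delta^{\Z}_{k,r}\}$.
\end{theorem}

For graphs, Glock, K\"uhn, Lo, Montgomery and Osthus~\cite{GKLMO} proved that $\delta_{2,r}=\delta^*_{2,r}$. For $k\ge3$ the closest result is due to Henderson and Postle~\cite{HP}, who showed that $\delta_{k,r}\le\max\{\delta^*_{k,r},1-c_k/\binom r{k-1}\}$. Their second term is the cost of embedding absorbers. Theorem~\ref{thm:threshold} replaces it by a term that is necessary.

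\subsection{Absorption by shattering}
We do not embed absorbers of bounded size. Instead we find large ones by counting. Let $R$ be a random $k$-graph, and let $(Z_z)_{z\in\cP}$ be many small disjoint edge sets. For a typical $x\in\{0,1\}^{\cP}$, the nibble packs the union of $R$ and the sets $Z_z$ with $x_z=1$, up to a small leave $F$. There are so few small leaves that a large family $\cF$ of vectors $x$ share the same $F$. Once this $F$ is deleted, every $x\in\cF$ gives an exact decomposition.

Recall that $\cF$ \emph{shatters} $\cI\subseteq\cP$ if every vector in $\{0,1\}^{\cI}$ is the restriction of a member of $\cF$. The sets indexed by $\cI$ can then be absorbed or not, as we please. The following lemma, in which $\mathrm H$ denotes entropy in bits, says that $\cI$ can be made to contain most of a random set.

\begin{lemma}[The model case]\label{lem:model}
Let $x$ be uniform on $\{0,1\}^{\cP}$, let $F$ be a discrete random variable, and let $\cF$ be the support of $x$ conditional on $F$. Mark each element of $\cP$ with probability $1/4$, independently of each other and of $(x,F)$. Then there is a random set $\cI$, shattered by $\cF$, such that the expected number of marked elements outside $\cI$ is at most $2\mathrm H(F)$.
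\end{lemma}

We have no control over the coordinates outside $\cI$. We therefore hide the sets we wish to absorb among many \emph{dummies} of the same shape. Each dummy comes with extra edges that make both values of its coordinate harmless. The lemma cannot distinguish the two kinds of set, so only a small proportion of the genuine ones fail, however few they are. The failures are passed on to a fresh copy of the construction.

\subsection{Sparse absorbers}
Put $\dd=\max\{\delta^*_{k,r},\delta^{\Z}_{k,r}\}$. The argument above leads to the following absorption theorem.

\begin{theorem}\label{thm:absorber}
For all $r>k\ge2$ and $\varepsilon>0$ there is $C_0$ such that the following holds. Let $\delta_{k-1}(G)\ge(\dd+\varepsilon)n$ and $p_0\le\zeta\le\log^{-C_0}n$, and let $X\subseteq G$ have maximum codegree at most $\zeta n$. With probability $1-n^{-\omega(1)}$, $(G\setminus X)_{\zeta\log^{C_0}n}$ contains a $k$-graph $A$ such that $A\cup L$ has a $K_r^{(k)}$-decomposition for every divisible $L\subseteq X$.
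\end{theorem}

It yields exact decompositions whenever divisibility permits.

\begin{theorem}\label{thm:exact}
For all $r>k\ge2$ and $\varepsilon>0$ there is $C$ such that the following holds. Let $\delta_{k-1}(G)\ge(\dd+\varepsilon)n$, $p\ge p_0\log^Cn$ and $p'=(1-\log^{-C}n)p$, and couple $G_{p'}\subseteq G_p$ in the usual way. With probability $1-n^{-\omega(1)}$, every divisible $H$ with $G_{p'}\subseteq H\subseteq G_p$ has a $K_r^{(k)}$-decomposition.
\end{theorem}

By Theorem~\ref{thm:threshold} and the case $p=1$, the constant $\dd$ cannot be lowered here.

\medskip\noindent\textbf{Proof outline and organization.}
Section~\ref{sec:model} proves Lemma~\ref{lem:model}. Section~\ref{sec:reduction} reduces Theorem~\ref{thm:absorber} to a covering step that halves an exceptional set of edges. Sections~\ref{sec:tools} and~\ref{sec:hosts} supply the probabilistic tools and the properties of dense hosts. Section~\ref{sec:nibble} treats approximate decompositions and deduces the other three theorems from Theorem~\ref{thm:absorber}. Sections~\ref{sec:gadgets} and~\ref{sec:step} prove the covering step. Appendix~\ref{app} shows that $\delta^*_{k,r}\le\delta_{k,r}$.

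Several ingredients are borrowed. The scheme of reserve, absorber and nibble follows Delcourt and Postle~\cite{DPI}, and our petals and frames are based on the anti-edges and fake edges of~\cite{DKP,DPI}. Solving modulo a constant and correcting by local decoders follows Keevash~\cite{KeevashShort}. We sample dense hosts as in~\cite{DHLP,Tran}.

\subsection*{Notation}
We fix $k,r,\varepsilon$ and let $n\to\infty$. Implicit constants depend only on $k,r,\varepsilon$, and $\tO(t)$ means at most $t\log^{O(1)}n$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $n^{-\omega(1)}$. We write $\Delta(H)$ for the maximum codegree. A \emph{host} is a $k$-graph on $[n]$ with minimum codegree at least $(\dd+\varepsilon-o(1))n$. Deleting a subgraph of maximum codegree $o(n)$ from a host leaves a host.

We identify a $k$-graph with its edge set and its indicator vector. A \emph{clique} is a copy of $K_r^{(k)}$, also identified with its vertex set. Divisibility extends to integer vectors in the obvious way. We put $N=\prod_{i<k}\binom{r-i}{k-i}$, so that $N$ times any integer vector is divisible. The lattice generated by the cliques of $J$ is $\Lambda(J)$.

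A \emph{petal} at a $k$-set $f$, its \emph{root}, is a clique containing $f$ with the edge $f$ removed. Its other $r-k$ vertices are \emph{new}. A $k$-graph on $[n]$ is \emph{rich} if it contains $\Omega(n^{r-k})$ petals at every $k$-set. A \emph{Poisson process} on a finite set gives the elements independent Poisson multiplicities, whose means are the \emph{intensities}.

\section{Shattering a random set of coordinates}\label{sec:model}
We use Pajor's form~\cite{Pajor} of the Sauer--Shelah lemma: a family $\cF\subseteq\{0,1\}^{\cP}$ shatters at least $|\cF|$ sets.

\begin{proof}[Proof of Lemma~\ref{lem:model}]
Condition on $F$, and let $\cI$ be uniform among the sets shattered by $\cF$. Reveal $\cI$ one element at a time, and let $s_z$ be the conditional probability that $z\in\cI$ when $z$ is reached. With $h$ the binary entropy function, the chain rule and Pajor's bound give
\[
 \sum_z\E[1-h(s_z)\mid F]\le|\cP|-\log_2|\cF|.
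\]
The right side has expectation at most $\mathrm H(x)-\mathrm H(x\mid F)\le\mathrm H(F)$.

Generate $\cI$ from independent uniform variables $u_z\in[0,1]$ by including $z$ when $u_z\le s_z$, and mark $z$ when $u_z\le1/4$. The marks have the required law. Since $1-h(1/4)>1/8$, the probability that $z$ is marked and lies outside $\cI$ is at most $\frac14\PP(s_z<1/4)\le2\E[1-h(s_z)]$. Now sum over $z$.
\end{proof}

\section{From the model to sparse absorbers}\label{sec:reduction}
Lemma~\ref{lem:model} bounds failures only on average, and a general host has no symmetry that would spread them evenly. We therefore keep track of an exceptional set of edges and shrink it in stages.

\subsection{Parameters, complexes and domination}
Let $\ell=\ell(k,r,\varepsilon)$ be a large integer. Choose large constants $C_1,C_2,C_3$ in this order, and let
\begin{equation}\label{eq:parameters}
 \eta=\log^{-C_1}n,\qquad\gamma=\eta^{5\ell},\qquad D=\log^{C_2}n,\qquad p_0\log^{C_3}n\le\xi\le\log^{-C_3}n.
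\end{equation}
The exponents hidden in $\tO$ will never depend on $C_1,C_2,C_3$. In particular $\tO(\eta)=o(1)$.

A \emph{complex} is a possibly empty family $\cK$ of vertex sets of size at most $\ell$, closed under taking subsets, such that for each $S\in\cK$ with $|S|<\ell$ at most $\eta n$ vertices $v$ satisfy $S\cup\{v\}\notin\cK$. Thus a random enlargement of $S\in\cK$ to size at most $\ell$ stays in $\cK$ with probability $1-O(\eta)$. The \emph{mass} of a family $\cN$ of sets is $\sum_{S\in\cN}n^{-|S|}$. The \emph{defect} of $\cK$ is the mass of the sets of size at most $\ell$ outside $\cK$. It is always less than $3$.

Let $q=(q_e)$ assign a probability to every $k$-set, and write $q^F=\prod_{e\in F}q_e$. A random $k$-graph is \emph{dominated by $q$} if it can be coupled so as to lie, w.o.p., in the binomial random $k$-graph with these edge probabilities. If $\tO(1)$ random $k$-graphs are produced in turn, and each is dominated by a fixed vector conditional on the past, then their union is dominated by the sum of the vectors.

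For a set $B$ of $k$-sets, a \emph{$B$-cover} of $H$ is a packing of cliques of $H$ that covers $H\cap B$.

\subsection{The covering step}
\begin{proposition}[Covering step]\label{prop:step}
Let $G^-\subseteq G$ be hosts, let $\cK$ be a complex of defect $\beta\ge n^{-k}$, and let $B$ consist of the $k$-sets outside $\cK$. There are
\begin{itemize}
\item a complex $\cK'$ of defect at most $\beta/2$,
\item a subgraph $P\subseteq G^-$ with $\Delta(P)\le n/\log^2n$, and
\item a family $\cX$ of $k$-graphs, closed under taking subgraphs, with $G_\xi\in\cX$ w.o.p.,
\end{itemize}
with the following property. Let $L^0\subseteq X\subseteq(G\cap\cK')\setminus P$ with $X\in\cX$. Then there is a random $A\subseteq P$, dominated by $\tO(\xi)$ on $B$ and $\tO(\eta\xi)$ off $B$, such that w.o.p.\ $A\cup L$ has a $B$-cover for every $L\subseteq X$ with $L-L^0$ divisible.
\end{proposition}

The factor $\eta$ off $B$ is what allows the step to be repeated.

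\begin{proof}[Proof of Theorem~\ref{thm:absorber}]
Put $C_0=2C_3$ and $\xi=\zeta\log^{C_3}n$, and work in the host $G\setminus X$. Start with $\cK_0=\emptyset$. Given $\cK_j$, apply Proposition~\ref{prop:step} with $G^-=G\setminus(X\cup P_0\cup\dots\cup P_{j-1})$ to obtain $B_j$, $\cK_{j+1}$, $P_j$ and $\cX_j$. After $t=O(\log n)$ steps the defect is below $n^{-k}$, so $\cK_t$ contains every $k$-set.

By Lemma~\ref{lem:petals}(i) below, w.o.p.\ a binomial subgraph of $G\setminus(X\cup\bigcup_jP_j)$ of density $\xi/2$ contains disjoint petals at all edges of $X$. Let $X_t=L_t^0$ be their union. For $j=t-1,\dots,0$, apply the property of step $j$ to $L^0_{j+1}\subseteq X_{j+1}$ to obtain $A_j$. Put $X_j=(X_{j+1}\cup A_j)\setminus B_j$, and let $L_j^0$ be the leave of a $B_j$-cover of $A_j\cup L^0_{j+1}$. Then $X_j$ lies in $\cK_j$, avoids $P_0,\dots,P_{j-1}$, and is dominated by $\xi/2+t\cdot\tO(\eta\xi)\le\xi$. So w.o.p.\ every application is legitimate. The $k$-graph $A=X_t\cup\bigcup_jA_j$ is dominated by $\tO(\xi)\le\zeta\log^{C_0}n$.

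Let $L\subseteq X$ be divisible. Cover each edge of $L$ together with its petal, and let $L_t$ be the rest of $X_t$. Then $L_t-L_t^0$ is divisible. If $L_{j+1}-L^0_{j+1}$ is divisible, then $A_j\cup L_{j+1}$ has a $B_j$-cover, and its leave $L_j\subseteq X_j$ again has $L_j-L_j^0$ divisible. Since $X_0=\emptyset$, these packings together decompose $A\cup L$.
\end{proof}

\section{Concentration and coupling tools}\label{sec:tools}
We use the Kim--Vu inequality~\cite{KV} in the following form. Let $Y$ be a multilinear polynomial of bounded degree, with nonnegative coefficients, in $n^{O(1)}$ independent Bernoulli variables. If all its partial derivatives of positive order have expectation at most $M$, then w.o.p.\ $|Y-\E Y|=\tO(\sqrt{M\E Y}+M)$.

\subsection{Counting petals}
Convexity of $j\mapsto\binom{k+j}k$ gives $n^{-j}\le p_0^{\binom{k+j}k-1}$ for $0\le j\le r-k$. In particular $p_0\ge n^{-1/2}$. Thus a nonempty $k$-graph $F$ spanning $v\le r$ vertices satisfies
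\begin{equation}\label{eq:density}
 n^{k-v}\le p_0^{|F|-1},\qquad
 \PP(\text{a uniformly random petal at $f$ contains }F)=O(p_0^{|F|})
\end{equation}
for every $k$-set $f$; for the second bound apply the first to $F\cup\{f\}$. By Kim--Vu, if $y/p_0$ exceeds a suitable power of $\log n$, then for any family of $\Omega(n^{r-k})$ petals of $G$ at $f$,
\begin{equation}\label{eq:count}
 \text{w.o.p.\ $\Theta(n^{r-k}y^{m-1})$ of these petals lie in $G_y$.}
\end{equation}

Let $\sigma\le1\le\mu$. A multiset of vertex sets of bounded size is \emph{$(\sigma,\mu)$-bounded} if each $S$ with $|S|<k$ lies in at most $\sigma n^{k-|S|}$ members and each $k$-set lies in at most $\mu$. A \emph{pattern} extends an ordered set by a bounded sequence of further vertices. It declares certain disjoint runs of $r-k$ of them to be the new vertices of petals, each rooted at $k$ specified earlier vertices. There are $O(1)$ patterns of any given size.

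\begin{lemma}\label{lem:pattern}
Extend each member of a $(\sigma,\mu)$-bounded multiset by uniformly random vertices according to a pattern. For nonempty $F$, the expected number of members whose petals together contain $F$ is $O((\sigma+\mu p_0)p_0^{|F|-1})$.
\end{lemma}
\begin{proof}
Fix an assignment of the edges of $F$ to the petals of the pattern. Let $F_1$, spanning $v$ vertices, be the part assigned to the earliest petal that receives any edge. By \eqref{eq:density}, each remaining edge costs a factor $O(p_0)$. The expected number of members for which the root of the earliest petal meets $V(F_1)$ in a given set $S$ is $O(\sigma n^{k-|S|})$ if $|S|<k$, and $O(\mu)$ if $|S|=k$. The petal then contains $F_1$ with probability $O(n^{|S|-v})$ in the first case and $O(p_0^{|F_1|})$ in the second. The result follows from \eqref{eq:density}.
\end{proof}

\subsection{Planted structures inside a binomial hypergraph}
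The next lemma lets us plant structures at random and find them in $G_p$ afterwards. It is in the spirit of Riordan's coupling~\cite{Riordan}.

\begin{lemma}\label{lem:coupling}
Consider a Poisson process with intensities $\pi_A$ on an indexed family of $n^{O(1)}$ nonempty $k$-graphs $A$ of bounded size. There is $K=\tO(1)$ such that, if $\sum_{A\supseteq F}\pi_A\le q^F/K$ for every nonempty $F$, then the union of the process is dominated by $q$.
\end{lemma}
\begin{proof}
Let $W$ be binomial with probabilities $q$. \emph{Select} each $A\subseteq W$ independently with probability $\theta_A=2\pi_A/q^A\le1$, and reveal in a fixed order which members are selected. It suffices to show that, w.o.p., every $A$ is selected with conditional probability at least $\pi_A$ given the history $\mathcal H$ before it.

Let $Y_A(W)$ be the sum of $\theta_{A'}$ over all $A'\subseteq W\cup A$ that share an edge with $A$. This is a polynomial in the edges outside $A$. Its derivative with respect to a possibly empty set $F$ has expectation at most
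\[
 \sum_{\emptyset\ne F'\subseteq A}\ \sum_{A'\supseteq F\cup F'}2\pi_{A'}/q^{F\cup F'}=O(1/K).
\]
So $Y_A\le1/4$ w.o.p., and by Markov's inequality $\PP(Y_A\le1/4\mid\mathcal H)\ge2/3$ w.o.p.

Given $\mathcal H$, the density $g(W)$ of $W$ relative to its original law vanishes unless $W$ contains the members selected so far. Otherwise it is proportional to the product of $1-\theta_{A'}$ over the earlier unselected $A'\subseteq W$. Hence $g(W\cup A)\ge(1-Y_A(W))_+\,g(W)$, and
\[
 \PP(A\subseteq W\mid\mathcal H)=q^A\,\E g(W\cup A)\ge q^A\,\E[(1-Y_A)_+\mid\mathcal H]\ge q^A/2.
\]
Multiplying by $\theta_A$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:petals}
Let $G'\subseteq G$ be rich. There is $K=\tO(1)$ such that the following hold w.o.p.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $K(\sigma+\mu p_0)\le q\le1$, then $G'_q$ contains pairwise edge-disjoint petals at all members of a given $(\sigma,\mu)$-bounded multiset of $k$-sets.
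\item If $Kp_0\le q\le1$, then every vector in $\Z^G$ is congruent modulo $\Lambda(G)+N\Z^G$ to a subgraph of $G'_q$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Give each member a Poisson list of uniformly random petals, of mean length $\log^2n$. By Lemmas~\ref{lem:pattern} and~\ref{lem:coupling}, the union of the lists is dominated by $q/\log n$, so w.o.p.\ it has maximum codegree $o(n)$. A $k$-graph $H$ meets only an $O(\Delta(H)/n)$ proportion of the petals at any root. Revealing the lists in turn, we therefore find in each, w.o.p., a petal of $G'$ disjoint from the earlier choices.

(ii) By \eqref{eq:count} there is $Y\subseteq G'$ with $\Delta(Y)=\tO(p_0n)$ that contains a petal at every $k$-set. By (i), $G'_q$ contains disjoint petals, $N$ at each edge of $Y$. An edge of $G$ is congruent to minus any of its petals in $G$. So every vector is congruent to one supported on $Y$ with entries in $(-N,0]$, and hence to a union of the disjoint petals.
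\end{proof}

\section{Dense hosts and their lattices}\label{sec:hosts}
\subsection{Weights and samples}
Tran~\cite[Theorem~1.4]{Tran} proved that, for fixed $\varepsilon>0$, every large $k$-graph with minimum codegree at least $(\delta^*_{k,r}+\varepsilon)n$ has a fractional decomposition with all weights $O(n^{k-r})$. Applying this after adding any one $k$-set shows that every such $k$-graph is rich.

\begin{lemma}\label{lem:targets}
Let $G$ be a host and $t\in[1-o(1),1]^G$. There are nonnegative clique weights, each $O(n^{k-r})$, that give every $e\in G$ total weight $t_e\pm n^{-\omega(1)}$.
\end{lemma}
\begin{proof}
Keep each edge $e$ independently with probability $t_e$. The result is a host w.o.p. Average the fractional decompositions supplied by Tran's theorem.
\end{proof}

Call $J$ \emph{lattice-complete} if $\Lambda(J)$ contains every divisible vector supported on $J$.

\begin{lemma}\label{lem:complete}
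Every sufficiently large $k$-graph $J$ with $\delta_{k-1}(J)\ge(\dd+\varepsilon/3)|V(J)|$ is lattice-complete.
\end{lemma}
\begin{proof}
Call a subgraph \emph{thin} if its maximum codegree is $o(|V(J)|)$. By Lemma~\ref{lem:petals}(ii), deleting a thin subgraph leaves a divisible $J'\subseteq J$. If $H\subseteq J'$ is thin and divisible, then $J'$ and $J'\setminus H$ both have signed decompositions, so $H\in\Lambda(J)$. Taking $H$ to be a union of $N$ disjoint petals at $e\in J$ shows that $Ne\in\Lambda(J)$. By Lemma~\ref{lem:petals}(ii) again, every divisible vector on $J$ is now congruent modulo $\Lambda(J)$ to a thin divisible subgraph of $J'$.
\end{proof}

Let $G$ be a host and $Z$ a vertex set of bounded size. A \emph{sample over $Z$} is a set $U$ obtained by adding to $Z$ a sufficiently large constant number of uniformly random vertices. It is \emph{good} if $G[U]$, with all edges inside $Z$ removed, has minimum codegree at least $(\dd+\varepsilon/3)|U|$. Hoeffding's inequality and a union bound over the $(k-1)$-sets of positions show that a sample is good with probability at least $3/4$. If $U$ is good, then $G[U]$ contains a petal at every $k$-subset of $U$. Moreover $G[U]$ is lattice-complete, and remains so after deleting any edges inside $Z$.

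\subsection{Generating the lattice from most cliques}
The following argument adapts the random cones used to prove coboundary expansion~\cite{MW}.

\begin{lemma}\label{lem:cone}
Let $\cN$ be a family of at most $\alpha n^r$ cliques of a host $G$. There is $B^*\subseteq G$ with $|B^*|=O(\alpha n^k)$ such that every divisible vector supported on $G\setminus B^*$ is an integer combination of cliques of $G$ outside $\cN$.
\end{lemma}
\begin{proof}
For each $S$ with $|S|\le k$, in order of size, let $U_S$ be a sample over $S\cup\bigcup_{S'\subsetneq S}U_{S'}$, conditioned to be good. For a uniformly random $k$-set $e$, the sequence of vertices generating $U_e$ has bounded length and bounded density relative to the uniform law. So $U_e$ contains a member of $\cN$ with probability $O(\alpha)$. Let $\cS$ be the down-closed family of those $S$ for which $U_S$ contains no member of $\cN$. Fix an outcome in which $B^*=G\setminus\cS$ has size $O(\alpha n^k)$.

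Let $\Gamma$ be the quotient of $\Z^G$ by the cliques outside $\cN$. Call $T\setminus U_\emptyset$ the \emph{trace} of a set $T$. For each $k$-set $f$ with trace $S\in\cS$, let $\chi(f)\in\Gamma$ be minus the class of a petal at $f$ in $G[U_S]$, and extend $\chi$ linearly. If $f\in G$, then $\chi(f)$ is the class of $f$. If $Q$ is any $r$-set with trace $S\in\cS$, then the petals at its $k$-subsets sum to a divisible vector on $G[U_S]$. Since $G[U_S]$ is lattice-complete, $\chi(Q)=0$.

It therefore suffices to write a divisible vector $b$, whose edges have traces in $\cS$, as an integer combination of such $r$-sets. Let $S$ be a largest trace in the support of $b$. The link of $S$ in $b$ is supported on $U_\emptyset$ and is divisible for the parameters $(k-|S|,r-|S|)$. Graver and Jurkat~\cite{GJ} and Wilson~\cite{WilsonZ} proved that a divisible vector on at least $r+k$ vertices is an integer combination of cliques of the complete hypergraph; the case $|S|=k$ is trivial. Subtracting the corresponding $r$-sets with trace $S$ removes that trace from the support, and introduces only proper subsets of it. Repeating this reduces $b$ to zero.
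\end{proof}

\begin{lemma}\label{lem:clean}
If a family $\cN$ of sets of size at most $\ell$ has mass $\alpha$, then some complex of defect at most $\eta^{-2\ell}\alpha$ is disjoint from $\cN$.
\end{lemma}
\begin{proof}
Put $d(S)=\sum_{S\subseteq T\in\cN}n^{|S|-|T|}$ and $\theta=\eta/(\ell2^\ell)$. Call $S$ \emph{heavy} if $d(S)\ge\theta^{\ell-|S|}$; the members of $\cN$ are heavy. Since $\sum_{v\notin S}d(S\cup\{v\})\le\ell n\,d(S)$, a set that is not heavy has at most $\ell\theta n$ heavy one-vertex extensions. Hence the sets with no heavy subset form a complex. The heavy sets have mass at most $\theta^{-\ell}\sum_Sd(S)n^{-|S|}\le\theta^{-\ell}2^\ell\alpha$, and their supersets have at most three times this mass.
\end{proof}

\section{Random loads and approximate decompositions}\label{sec:nibble}
We use two results on an $m$-uniform hypergraph with maximum degree at most $d$ and codegrees at most $d^{1/2}$, where $d$ is large.
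\begin{itemize}
\item Its edges can be partitioned into $d+d^{1-1/(2m)}\log^5d$ matchings (Molloy and Reed~\cite{MR}; see~\cite[Theorem~2.1]{EGJ}).
\item Put $c=1/(100m^2)$. Suppose there are at most $\exp(d^{c^2})$ edges, and that at most $\exp(d^{c^2})$ nonnegative weight functions on the edges are given, each with total weight at least $d^{3/2}$ times its maximum. Then some matching receives a $(1\pm d^{-c})/d$ share of each of them (Ehard, Glock and Joos~\cite[Theorem~1.2]{EGJ}).
\end{itemize}
The next lemma provides the hypergraph to which they are applied. It holds whenever $D$ is a sufficiently large fixed power of $\log n$.

\begin{lemma}\label{lem:regular}
Let $G'$ be a host, $\cK$ a complex, $B$ the set of $k$-sets outside $\cK$, and $p_0D\eta^{-3}\le q\le1$. Let $U\subseteq B\setminus G'$. Suppose each $S$ with $|S|<k$ lies in $o(qn^{k-|S|})$ edges of $U$, and in $o(\eta qn^{k-|S|})$ if $S\in\cK$. Let $R\subseteq G'$ be binomial with density $q$ on $B$ and $\eta q\log n$ off $B$. Then w.o.p.\ there is a family of cliques of $U\cup R$ in which each edge of $(U\cup R)\cap B$ lies $D\pm D^{2/3}$ times, each other edge at most $D$ times, and each pair of edges at most $D^{1/2}$ times.
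\end{lemma}
\begin{proof}
For each $u\in U$, spread weight one evenly over the cliques formed by $u$ and a petal in $G'$. An edge $g\in G'$ then has load $\theta_g=o(q)$, and $\theta_g=o(\eta q)$ if $g\in\cK$. Apply Lemma~\ref{lem:targets} to $G'$ with $t_g=1-\theta_g/q$, and add $q$ times the resulting weight to every clique with an edge in $B$. Write $\psi(F)$ for the total weight of the cliques containing the edge set $F$. Put $q_e=1$ on $U$ and $q_e=\PP(e\in R)$ on $G'$.

For $e\in(U\cup G')\cap B$ we have $\psi(e)/q_e=1\pm n^{-\omega(1)}$. For $e\in G'\setminus B$ only $O(\eta n^{r-k})$ cliques through $e$ meet $B$, so $\psi(e)/q_e=o(1)$. Let $|F|\ge2$. By \eqref{eq:density} and Lemma~\ref{lem:pattern}, $\psi(F)$ is $O(qp_0^{|F|-1})$, $O(p_0^{|F|-1})$ or zero, according as $F$ has no edge, one edge or several edges in $U$. In every case $D\psi(F)/q^F\le1$.

Choose each clique $Q$ of $U\cup R$ independently with probability $D\psi(Q)/q^Q$. Given $R$, the expected number of chosen cliques containing a set $F\subseteq U\cup R$ is a polynomial in the edges of $R$ outside $F$. It has mean $D\psi(F)/q^F$, and its expected derivatives are of the form $D\psi(F')/q^{F'}\le1$ with $F'\supsetneq F$. The Kim--Vu and Chernoff inequalities finish the proof.
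\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Couple all the $G_t$ by uniform edge labels. Put $\zeta=p/\log^{C_0+2}n$ and $p''=(1-4/\log^2n)p$. Let $X=G_p\setminus G_{p-2\zeta}$ and $X'=G_{p-\zeta}\setminus G_{p-2\zeta}$. W.o.p.\ $\Delta(X)\le3\zeta n$, and Theorem~\ref{thm:absorber} gives an absorber $A\subseteq G_{p-2\zeta}\setminus G_{p''}$ for $X$. Let $U=G_p\setminus(G_{p''}\cup X\cup A)$. Given the labels in $(p'',p]$, the $k$-graph $R=G_{p''}$ is a binomial subgraph of a host, of density $(1-o(1))p$. Apply Lemma~\ref{lem:regular} with $\cK=\emptyset$ and with $D$ a power of $\log n$ that is large in terms of $C_0$. We then take $C$ larger still.

Put $M=n^{r-k}\zeta^{m-1}$. By \eqref{eq:count}, every $k$-set has $\Omega(M)$ petals in $X'$. For $g\in X'$, let $\omega_g(f)$ count the petals at $f$ in $X'$ that contain $g$. By \eqref{eq:density} and Kim--Vu, w.o.p.
\[
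 \sum_{f\in U\cup R}\omega_g(f)=O\bigl(M(p/\zeta)^{m-1}\bigr),\qquad\max_f\omega_g(f)=\tO(Mp_0/\zeta).
\]
Apply the Ehard--Glock--Joos theorem to those functions $Q\mapsto\sum_{f\in Q}\omega_g(f)$ that satisfy its hypothesis. For any other $g$, the first sum above is $O(D^{1/2})$ times the maximum. We obtain a packing of $U\cup R$ whose leave $F$ satisfies, for every $g\in X'$,
\[
 \sum_{f\in F}\omega_g(f)\le O\bigl(D^{-c}M(p/\zeta)^{m-1}\bigr)+\tO(D^{1/2}Mp_0/\zeta)=o(M).
\]
So each petal in $X'$ at an edge of $F$ shares an edge with only $o(M)$ others. By Haxell's theorem~\cite{Haxell}, a graph whose vertices are partitioned into classes of size at least twice its maximum degree has an independent transversal. Hence $F$ can be covered using disjoint petals in $X'$.

We have packed $G_p\setminus(X\cup A)$ and part of $X'$, and all these cliques lie in $G_{p'}$. If $H$ is as in the theorem, its uncovered part is $A\cup L$ with $L\subseteq X$. As $H$ is divisible and $A$ is decomposable, $L$ is divisible. So $A\cup L$ is decomposable.
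\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
Theorem~\ref{thm:exact} with $p=1$ gives $\delta_{k,r}\le\dd$. Clearly $\delta^{\Z}_{k,r}\le\delta_{k,r}$, and Proposition~\ref{prop:app} gives $\delta^*_{k,r}\le\delta_{k,r}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $p'$ be as in Theorem~\ref{thm:exact}. For a larger constant in the bound on $p$, Lemma~\ref{lem:petals}(ii) gives, w.o.p., a subgraph $F\subseteq G_p\setminus G_{p'}$ with $G_p\setminus F$ divisible. Take $F$ minimal, so that it has no nonempty divisible subgraph. The degree residues of an edge lie in an abelian group $\Gamma$ of exponent at most $N$ and order $\exp(O(n^{k-1}))$. Any $N(1+\log|\Gamma|)$ elements of such a group have a nonempty subsequence with sum zero~\cite[Theorem~1.1]{AGP}. Hence $|F|=O(n^{k-1})$, and Theorem~\ref{thm:exact} decomposes $G_p\setminus F$.
\end{proof}

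\section{Frames, gadgets and reservoirs}\label{sec:gadgets}
From now on we work in the setting of Proposition~\ref{prop:step}.

\subsection{Frames}\label{sec:frames}
A \emph{flower} with \emph{centre} $Q$ is a union of $m$ petals, one at each $k$-subset of the $r$-set $Q$, whose new vertices are all distinct and outside $Q$. The edges of $Q$ are not part of the flower and need not be present. Flowers are divisible. A frame uses them to imitate a family of overlapping cliques.

We need Montgomery's template~\cite[Lemma~10.7]{Montgomery}. For every $h\ge h_0$ there is a bipartite graph of maximum degree at most $100$, with $3h$ vertices on the left and $2h$ \emph{fixed} and $2h$ \emph{flexible} vertices on the right, such that the left side can be matched onto the fixed vertices together with any $h$ flexible ones.

Let $\cG^0\subseteq\cG$ be multisets of cliques, $L^0$ a $k$-graph and $E$ a set of $k$-sets. Their \emph{frame} is the following union of edge-disjoint petals, with a list of flowers made from them. Attach a flower to each $Q\in\cG$, and one more petal at each $e\in L^0\cap E$. Suppose $e\in E$ now has $d_e>0$ petals. Let $c_e$ count the cliques of $\cG\setminus\cG^0$ through $e$, and take a template with $h=\max\{d_e,h_0\}$. Identify the $d_e$ petals with flexible vertices. Attach further petals at $e$ to represent $h-c_e$ other flexible vertices and all the fixed ones, and delete the unrepresented flexible vertices. For each left vertex, take an $r$-set $Q\supset e$ and attach petals at its $k$-subsets other than $e$. Each edge of the template now gives a flower with one of these centres. Every petal lies in at most $101$ listed flowers.

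\begin{lemma}\label{lem:frame}
Let $L$ be edge-disjoint from the frame, and let $\cG'\subseteq\cG$ satisfy $L+\sum\cG'=L^0+\sum\cG^0$ on $E$. Then the union of $L\cap E$ and the frame can be partitioned into cliques, listed flowers, and petals rooted outside $E$.
\end{lemma}
\begin{proof}
Use the flowers attached to $\cG'$. At $e\in E$, exactly $c_e+L(e)$ of the first $d_e$ petals remain. If $e\in L$, combine one of them with $e$. Then $h$ flexible petals remain at $e$, and a matching in the template covers the rest of the structure at $e$ by flowers.
\end{proof}

\subsection{Bouquets and gadgets}
A \emph{bouquet} consists of a clique, a flower centred on it, and a petal at each edge of the flower, all new vertices being distinct. The clique and the flower form its \emph{core}, and the last petals form its \emph{rim}. Let $v_0$ be its number of vertices. We regard bouquets as labelled copies of one fixed $k$-graph. Clearly
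\begin{equation}\label{eq:bouquet}
 \text{the core, the whole bouquet, and the union of flower and rim are all decomposable.}
\end{equation}
In particular the rim is divisible.

A \emph{demand} is a divisible $Z\subseteq G$ spanning at most $v_0$ vertices. A \emph{gadget} for $Z$ is built in $G^-$ as follows, with fresh vertices at each stage.
\begin{enumerate}
\item Attach a petal at each edge of $Z$. Their union $Z'$ is divisible.
\item Take a good sample $U$ over $V(Z')$, and let $J$ be $G^-[U]$ without the edges inside $V(Z)$. Write $Z'=\sum\cG^0-\sum\cG^1$ with multisets $\cG^0,\cG^1$ of cliques of $J$.
\item Attach the frame of $\cG^0\subseteq\cG^0\cup\cG^1$, with $L^0=\emptyset$ and $E$ the set of all $k$-sets, so that all its centres are cliques of $G^-$.
\item Give each listed flower its own rim, turning it into a bouquet.
\end{enumerate}
The \emph{body} of the gadget is the union of $Z'$ and the frame. Lemma~\ref{lem:frame}, with $L=Z'$ and with $L=\emptyset$, shows that
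\begin{equation}\label{eq:body}
 \text{the body, with or without $Z$, can be partitioned into cliques and listed flowers.}
\end{equation}
Since $J$ has no edge inside $V(Z)$, each of the bouquets meets $V(Z)$ in fewer than $k$ vertices.

Fix the choice in (2) for each of the finitely many labelled isomorphism types. Then a gadget has at most $s=O(1)$ bouquets, which we number. After padding with unused vertices, it is specified by a sequence of $\ell_1=O(1)$ vertices outside $V(Z)$, and its body and rims are the petals of a pattern. Since $G^-$ is rich, $\Omega(n^{\ell_1})$ sequences give gadgets. We take $\ell$ larger than $v_0+\ell_1$ and than the size of a sample over a $k$-set.

\subsection{Colours and reservoirs}\label{sec:layers}
The construction has $\lceil\log^2n\rceil$ \emph{rounds}. Each round has $\lceil\log^5n\rceil$ \emph{blocks}, and each block has $s$ \emph{layers}. To keep these apart we use a core colour for each block, a rim colour and a reservoir colour for each layer, and one frame colour. Give each edge of $G^-$ at most one colour, independently, each colour having probability $\log^{-10}n$. Let $P$ be the set of coloured edges.

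A bouquet \emph{belongs} to a layer if its core has the core colour of the block and its rim has the rim colour of the layer. A gadget \emph{belongs} to a block if, for each $i$, its $i$th bouquet belongs to the $i$th layer, and its body has the core colour.

Let $\sigma=\xi\log^{C'}n$, where $C'=C'(k,r,\varepsilon)$ is fixed at \eqref{eq:intensity} below. Put $\lambda=\sigma n^{k-v_0}$ and $q=\sigma\log n$. The \emph{experiment} of a layer has three independent inputs:
\begin{itemize}
\item a Poisson process $\Pi$ of intensity $4\lambda$ on the bouquets of the layer, in which each point is marked independently with probability $1/4$;
\item the union $W$ of the cores in independent processes of intensity $4\lambda$ on the other layers of the block;
\item a binomial subgraph $R$ of the reservoir colour, which keeps edges with probability $q\log^{10}n$ on $B$ and $\eta q\log^{11}n$ off $B$.
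\end{itemize}
A point of $\Pi$ is \emph{clean} if it shares no edge with $W$ or with another point. Let $\cP$ be the set of clean points. For $x\in\{0,1\}^{\cP}$, let $U(x)$ be the set of edges of $B$ in the rims of the points with $x_z=1$.

Choose $x$ uniformly. If $U(x)\cup R$ has a family of cliques as in Lemma~\ref{lem:regular}, partition it by the Molloy--Reed theorem and take a uniformly random class. Otherwise take the empty packing. Let $F$ be the set of uncovered edges of $(U(x)\cup R)\cap B$. None of this uses the marks. Apply Lemma~\ref{lem:model}, conditional on the unmarked inputs, to obtain $\cF$ and a shattered set $\cI\subseteq\cP$. By construction,
\begin{equation}\label{eq:reservoir}
 F\subseteq U(x)\cup R,\text{ and }(U(x)\cup R)\setminus F\text{ has a $B$-cover, for every }x\in\cF.
\end{equation}
For a bouquet $z$ of the layer, let $\varphi(z)$ be the probability that $z$ is clean but outside $\cI$ when it is added to $\Pi$ as a marked point. This depends only on $z$ and the colouring.

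\begin{lemma}\label{lem:colouring}
There is a colouring with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\Delta(P)\le n/\log^2n$, and every $k$-set has at least $n^{r-k}/\tO(1)$ petals of the frame colour.
\item Every demand has at least $n^{\ell_1}/\tO(1)$ gadgets in every block.
\item In all layers together, at most $\gamma\beta n^{v_0}$ bouquets have $\varphi(z)>\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) holds w.o.p.\ by Chernoff's inequality and \eqref{eq:count}. In (b) the expected number is $n^{\ell_1}/\tO(1)$, and edges inside $V(Z)$ are irrelevant. For $j\ge1$, there are $O(n^j)$ edges with $j$ vertices outside $V(Z)$, and each affects $O(n^{\ell_1-j})$ gadgets. So (b) holds w.o.p.\ by the bounded differences inequality.

For (c), fix a layer and include the colouring in the randomness. Reveal all colours except its reservoir colour, and then $\Pi$, $W$ and $x$. W.o.p.\ the remaining edges of $G^-$ form a host $G'$. In it $R$ is binomial as in Lemma~\ref{lem:regular}, with $(1+o(1))q$ in place of $q$. Each $k$-set lies in an expected $O(\sigma)=o(q)$ points of $\Pi$, and each $S\in\cK$ lies in $O(\eta n^{k-|S|})$ members of $B$. So w.o.p.\ $U(x)$ satisfies the hypotheses of that lemma. When its conclusion holds, a random class misses a given edge of $(U(x)\cup R)\cap B$ with probability at most $D^{-1/(4m)}$. Thus $\PP(e\in F)=O(qD^{-1/(4m)})$ for each $e\in B$. Since $F\subseteq B$ and $|B|\le\beta n^k$, subadditivity of entropy gives
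\[
 \mathrm H(F)\le\tO(D^{-1/(4m)})\,\sigma\beta n^k.
\]
By the Mecke formula~\cite[Theorem~4.1]{LP}, $\lambda\sum_z\varphi(z)$ is the expected number of clean marked points outside $\cI$, given the colouring. Conditioning does not increase entropy, so Lemma~\ref{lem:model} yields
\[
 \E\sum_z\varphi(z)\le2\mathrm H(F)/\lambda\le\tO(D^{-1/(4m)})\,\beta n^{v_0}.
\]
Sum over the layers. As $C_2$ is large in terms of $C_1$, Markov's inequality gives (c) with probability at least $1/2$.
\end{proof}

Fix this colouring. By Lemma~\ref{lem:clean} there is a complex $\cK^*$, of defect at most $\eta^{-2\ell}\gamma\beta$, such that $\varphi(z)\le\eta$ whenever $V(z)\in\cK^*$. Call a gadget of a block \emph{admissible} if its vertex set lies in $\cK^*$. This excludes only $O(\eta n^{\ell_1})$ gadgets for a demand $Z$ with $V(Z)\in\cK^*$. So such a demand has at least $n^{\ell_1}/\tO(1)$ admissible gadgets in every block.

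\section{Proof of the covering step}\label{sec:step}
\subsection{Sparse families}
For $|S|\le k$ put
\[
 w(S)=\begin{cases}1/\gamma,&|S|=k,\\ \xi n^{k-|S|},&|S|<k,\ S\notin\cK,\\ \eta\xi n^{k-|S|},&|S|<k,\ S\in\cK.\end{cases}
\]
Since $\cK$ is closed under taking subsets,
\begin{equation}\label{eq:w}
 w(S)\ge1/\gamma,\qquad w(S')n^{|S'|-|S|}\le w(S)\quad\text{for }S'\subseteq S.
\end{equation}
A multiset of vertex sets of bounded size is \emph{sparse} if each such $S$ lies in $\tO(w(S))$ members. By \eqref{eq:w} and Chernoff's inequality, w.o.p.\ it stays sparse if its members are enlarged independently, provided any $j\le k$ given vertices are added to a member with probability $\tO(n^{-j})$.

Call a random $k$-graph \emph{light} if it is dominated by $\tO(\xi)$ on $B$ and $\tO(\eta\xi)$ off $B$. By Lemma~\ref{lem:coupling} and \eqref{eq:parameters}, the union of a Poisson process of bounded $k$-graphs is light if
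\begin{equation}\label{eq:light}
 \sum_{A\supseteq F}\pi_A=\tO(\xi p_0^{|F|-1})\quad\text{for }F\ne\emptyset,\qquad\sum_{A\ni g}\pi_A=\tO(\eta\xi)\quad\text{for }g\notin B.
\end{equation}
We use this in two cases.

\emph{Extensions.} Give each member of a sparse family a Poisson number of uniformly random extensions by a pattern, with mean $\tO(1)$. The union of their petals is light. Indeed, Lemma~\ref{lem:pattern} gives the first bound in \eqref{eq:light}. Each edge of a petal has a new vertex, so the second sum is $\tO(\sum_{S\subsetneq g}w(S)n^{|S|-k})=\tO(\eta\xi)$.

\emph{Bouquets.} In a process of intensity $4\lambda$, the union of the bouquets whose rims meet $B$ is light. Indeed, a bouquet consists of one edge followed by petals. The first bound follows from \eqref{eq:density} if $F$ uses that edge, and otherwise from Lemma~\ref{lem:pattern} applied to $O(\sigma n^k)$ copies of the empty set. The second holds because only $O(\eta n^{v_0-k})$ bouquets through $g\in\cK$ meet $B$.

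\subsection{Construction of the absorber}
\begin{proof}[Proof of Proposition~\ref{prop:step}]
We first express the possible vectors $L-L^0$ through a sparse family of cliques. A frame turns these cliques into demands, which the rounds then absorb. If any event claimed to hold w.o.p.\ fails, we abandon the construction.

\proofstep{Step 1: Generate modulo $N$, and define $\cK'$ and $\cX$.}
The objects in this step are auxiliary, and their edges are not put into $A$. Let $y=\gamma\xi$ and $Y=G_y$. By \eqref{eq:count}, w.o.p.\ each $f\in G\cap\cK^*$ has $\Omega(n^{r-k}y^{m-1})$ petals in $Y$ that complete it to a clique in $\cK^*$. Choose one of them, $a_f$, uniformly and independently, and put $Q_f=f+a_f$. Let $Q^1,\dots,Q^M$, with $M=\lceil\xi n^k\rceil$, be independent and uniform among the $\Omega(n^r)$ cliques of $G$ in $\cK^*$. For $X\subseteq G\cap\cK^*$, let $\cG(X)$ consist of those cliques among
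\[
 Q^1,\dots,Q^M\qquad\text{and}\qquad Q_f\quad(f\in X\cup Q^1\cup\dots\cup Q^M)
\]
that have an edge in $B$.

For $|S|\le k$, let $E_S$ be the set of $f$ such that $Q_f$ contains $S$ and has an edge in $B$. There are $O(n^{r-k}w(S)/\xi)$ $r$-sets with these two properties. Given $Y$, the expectation of $|E_S|$ is at most a constant times
\[
 \sum_{Q}\sum_{f\in Q}\frac{\mathbf 1[Q-f\subseteq Y]}{n^{r-k}y^{m-1}},
\]
summed over those $r$-sets. This polynomial has mean $O(w(S)/\xi)$. By \eqref{eq:density} its expected derivatives are $O(1/y)$, and $1/y\le w(S)/\xi$. So w.o.p.\ $|E_S|=\tO(w(S)/\xi)$ for all $S$. Chernoff's inequality for the $Q^i$ then shows that $\cG(\emptyset)$ is sparse w.o.p.

Define a homomorphism $\tau:\Z^{G\cap\cK^*}\to(\Z/N)^{Y\cap B}$ by $\tau(f)=a_f\cap B$. Let $\Gamma_i$ be generated by $\tau(Q^1),\dots,\tau(Q^i)$. Given $\tau$, the probability that a further random clique maps outside $\Gamma_i$ is nonincreasing in $i$. These probabilities sum to at most $|Y\cap B|\log_2N$, since each proper increase at least doubles the group. Also $\E|Y\cap B|\le\gamma\beta\xi n^k$. Hence, with probability at least $1/2$, all but $O(\gamma\beta n^r)$ cliques of $G$ in $\cK^*$ lie in $\tau^{-1}(\Gamma_M)$.

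Fix an outcome with all these properties. All but $O(\eta^{-2\ell}\gamma\beta n^r)$ cliques of $G$ lie in $\tau^{-1}(\Gamma_M)$. By Lemma~\ref{lem:cone}, so does every divisible vector on $G$ that vanishes on a certain set $B^*$ of size $O(\eta^{-2\ell}\gamma\beta n^k)$. Lemma~\ref{lem:clean} gives a complex $\cK'\subseteq\cK^*$, disjoint from $B^*$, of defect $O(\eta^{-4\ell}\gamma\beta)\le\beta/2$. Let $\cX$ be the family of all $X$ with $|X\cap E_S|\le2\xi|E_S|+\log^2n$ for every $S$. It contains $G_\xi$ w.o.p.

Now let $X$ and $L^0$ be as in the proposition. Then $\cG(X)$ is sparse. If $b$ is divisible and supported on $X$, then $\tau(b)\in\Gamma_M$. So for some integers $c_i$,
\begin{equation}\label{eq:modN}
 \sum_fb_fQ_f-b\equiv\sum_ic_i\Bigl(\sum_{f\in Q^i}Q_f-Q^i\Bigr)\pmod N\quad\text{on }B.
\end{equation}

\proofstep{Step 2: Pass to a sparse family of demands.}
For each pair $(Q,e)$ with $Q\in\cG(X)$ and $e\in Q\cap B$, take an independent sample over $e$ in $G$, conditioned to be good and to lie in $\cK^*$. The divisible vector $Ne$ is a combination of the cliques of this sample with bounded coefficients. W.o.p.\ these cliques and $\cG(X)$ together form a sparse multiset $\cG^+$.

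Suppose $L\subseteq X$ and $b=L-L^0$ is divisible. By \eqref{eq:modN}, $b$ agrees modulo $N$ on $B$ with a combination of $\cG(X)$ with coefficients in $[0,N)$. If $e\in B$ lies in $d$ cliques of $\cG(X)$, then the error at $e$ is a multiple of $N$ of size at most $Nd$; here $d\ge1$ whenever $e\in X$. We correct it with the $d$ samples over $e$. Thus $b$ agrees on $B$ with a combination of $\cG^+$ whose coefficients are bounded in absolute value by an integer $c_0=O(1)$. Let $\cG$ consist of $2c_0$ copies of $\cG^+$, and let $\cG^0$ consist of $c_0$ of them. Then Lemma~\ref{lem:frame} applies to every such $L$, with $E=B$.

We embed this frame as follows. Choose the additional centres independently and uniformly, subject to lying in $\cK^*$. There are $O(1)$ of them for each clique of $\cG$, so w.o.p.\ all the centres together form a sparse family. Give each required petal a Poisson list of uniformly random candidates, with a sufficiently large mean $\tO(1)$. The union of the lists is light, so w.o.p.\ its maximum codegree is $\tO(\xi n)$. Reveal the lists in turn, and pick from each a candidate that
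\begin{itemize}
\item has the frame colour and is edge-disjoint from the earlier choices;
\item avoids $B$, if its root is not in $B$;
\item adds fresh vertices to each listed flower containing it, keeping the current vertex set of that flower, including its centre, in $\cK^*$.
\end{itemize}
By Lemma~\ref{lem:colouring}(a), a proportion $1/\tO(1)-\tO(\xi)-O(\eta)\ge1/\tO(1)$ of all candidates qualify. So this succeeds w.o.p.

Let $A_0$ be the frame and $\cZ_1$ its list of flowers. These are demands with vertex sets in $\cK^*$. Split them into $O(1)$ classes in which no two share a petal. Within a class the lists are independent, so w.o.p.\ $\cZ_1$ is sparse. By Lemma~\ref{lem:frame}, it remains to find a light $A'\subseteq P\setminus A_0$ such that $A'\cup\bigcup\cY$ has a $B$-cover for every edge-disjoint family $\cY\subseteq\cZ_1$.

\proofstep{Step 3: Run one round.}
Round $t$ starts with a multiset $\cZ_t$ of demands. Their vertex sets lie in $\cK^*$, and their edges have the frame colour or colours of earlier rounds. We maintain that
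\begin{equation}\label{eq:invariant}
 \text{each $S$ with $|S|\le k$ lies in at most $M_S=K_1K_2^{|S|}w(S)$ demands.}
\end{equation}
Here $K_1=\tO(1)$ is at least $\log^{10}n$ and makes \eqref{eq:invariant} true for $t=1$, and $K_2=\tO(1)$ is chosen in Step~5.

For each demand and each block of the round, take an independent Poisson process of constant intensity on the admissible gadgets, with total mean $\log^{-3}n$. Each gadget has intensity $\tO(n^{-\ell_1})$, and w.o.p.\ every demand receives a gadget. In a block, the $i$th bouquets of the gadgets form a Poisson process $T$ on the $i$th layer. A bouquet meets its demand in fewer than $k$ vertices, so the intensity of $T$ at $z$ satisfies
\begin{equation}\label{eq:intensity}
 \nu(z)\le\sum_{S\subseteq V(z),\,|S|<k}M_S\cdot\tO(n^{|S|-v_0})=\tO(\xi)\,n^{k-v_0}\le\lambda.
\end{equation}
The last inequality is how we choose $C'$. There is no circularity, since the exponents in $K_1$, $K_2$ and the gadget intensities do not involve $\sigma$.

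In each layer take an independent process $\Pi^+$ of intensity $4\lambda$. Independently for each of its points $z$, discard it with probability $\nu(z)/(4\lambda)$, mark it with probability $(\lambda-\nu(z))/(4\lambda)$, and otherwise leave it unmarked. The surviving points are the \emph{dummies}. Let $\Pi$ consist of the dummies and the points of $T$, the latter all marked. Let $W$ be the union of the cores in the processes $\Pi^+$ of the other layers of the block, and draw $R$ independently. Then $(\Pi,W,R)$ has exactly the law prescribed in Section~\ref{sec:layers}. Run the experiment to obtain $F$, $\cF$ and $\cI$.

A gadget \emph{succeeds} if each of its bouquets lies in the set $\cI$ of its layer, and its body shares no edge with another body or with a core from a process $\Pi^+$. Otherwise it \emph{fails}. Call a dummy \emph{active} if it is clean and its rim meets $B$. Let $A_t$ be the union of
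\begin{itemize}
\item the bodies of the successful gadgets,
\item the rims of the clean points of the processes $T$,
\item the active dummies, and the reservoirs $R$,
\end{itemize}
with the sets $F$ removed. These pieces are edge-disjoint, by the colouring and the definitions of cleanness and success. Given the past, $A_t$ is light, by the two cases following \eqref{eq:light} and the choice of $R$. Let $\cZ_{t+1}$ consist of the demands with no successful gadget, and the rims of the clean bouquets of the failed gadgets.

\proofstep{Step 4: Verify that the round absorbs.}
Let $\cY\subseteq\cZ_t$ be edge-disjoint and put $H=A_t\cup\bigcup\cY$. We claim that there is an edge-disjoint family $\cY'\subseteq\cZ_{t+1}$ of subgraphs of $H$ such that $H\setminus\bigcup\cY'$ has a $B$-cover.

Assign each $Z\in\cY$ to one of its successful gadgets, or put it in $\cY'$ if it has none. By \eqref{eq:body}, partition each successful body, together with any demand assigned to it, into cliques and listed flowers. For each bouquet $z$ of a successful gadget, set $x_z=0$ if its flower is used in the partition, and $x_z=1$ otherwise. In each layer these bouquets lie in $\cI$, so the values extend to some $x\in\cF$.

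By \eqref{eq:reservoir}, we can cover all edges of $H\cap B$ in $R$ and in the rims with $x_z=1$, using only edges of $H$ from these sets. The rims with $x_z=0$ are untouched and disjoint from $F$. If such a $z$ comes from a successful gadget, decompose its rim together with its flower, using \eqref{eq:bouquet}. If it comes from a failed gadget, put its rim in $\cY'$. For an active dummy, decompose the whole bouquet if $x_z=0$, and the core if $x_z=1$. The other clean dummies contribute nothing to $U(x)$ or to $A_t$. This proves the claim.

\proofstep{Step 5: Show that the demands die out.}
Add a fixed admissible gadget to the process of a block. Each edge lies in an expected $\tO(\xi)$ other bodies and bouquets. So the new gadget has a collision in its body, or a bouquet that is not clean, with probability $\tO(\xi)\le\eta$. In each layer the addition puts at most one marked point $z$ into $\Pi$ and does not change $W$ or $R$. Moreover $\varphi(z)\le\eta$, by admissibility. Hence the gadget fails with probability at most $(s+1)\eta$. By the Mecke formula, the expected number of failed gadgets in any class is at most $(s+1)\eta$ times the expected number of gadgets in that class.

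Each failed gadget accounts for at most $s+1$ members of $\cZ_{t+1}$, all inside its vertex set. To preserve \eqref{eq:invariant}, it therefore suffices to show that w.o.p.\ only $o(M_S)$ failed gadgets contain $S$.

First consider the gadgets that contain $S$ although their demands do not. By \eqref{eq:w}, their number is Poisson with mean at most
\[
 \tO(1)\sum_{S'\subsetneq S}M_{S'}n^{|S'|-|S|}=\tO(1)\,M_S/K_2,
\]
where the factor $\tO(1)$ involves neither $K_1$ nor $K_2$. Choose $K_2$ to make this mean $o(M_S)$. Then the number itself is $o(M_S)$ w.o.p.

Next consider the gadgets whose demands contain $S$. W.o.p.\ each block has at most $2M_S/\log^3n$ of them. Truncate the number of failed ones in each block at this value. The truncated counts are independent, and their sum has mean $O(\eta M_S\log^2n)\le M_S/\log n$. By Chernoff's inequality the sum is at most $2M_S/\log n$ w.o.p. So \eqref{eq:invariant} persists.

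Finally, the expected size of $\cZ_{t+1}$ given the past is $O(\eta\log^2n)|\cZ_t|\le|\cZ_t|/2$, where an abandoned construction counts as having no demands. Since $|\cZ_1|\le n^k$, w.o.p.\ no demand survives the $\lceil\log^2n\rceil$ rounds. Repeated use of Step~4 shows that $A'=\bigcup_{t\ge1}A_t$ has the property required in Step~2. The $k$-graph $A=A_0\cup A'$ lies in $P$ and is light, which proves the proposition.
\end{proof}

\appendix
\section{The fractional threshold is necessary}\label{app}
The threshold $\delta^*_{k,r}$ concerns all $k$-graphs, whereas $\delta_{k,r}$ concerns only divisible ones. The following comparison therefore needs an argument.

\begin{proposition}\label{prop:app}
We have $\delta^*_{k,r}\le\delta_{k,r}$.
\end{proposition}
\begin{proof}
Let $G$ be large with $\delta_{k-1}(G)\ge(\delta_{k,r}+\varepsilon)n$. Each step below holds for every fixed $\varepsilon>0$.

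\proofstep{Step 1: Almost every edge lies in a clique.}
Let $t=k!N$. Replace each vertex by a cluster of size $t$ and add $r$ extra vertices. The complete $k$-graph on this set is divisible. It stays divisible when we delete the complete $k$-partite $k$-graph corresponding to each non-edge of $G$. The result has minimum codegree at least $(\delta_{k,r}+\varepsilon/2)(nt+r)$, so it has a decomposition. Only $O(n^{k-1})$ of its edges fail to meet $k$ distinct clusters, and a clique with no such edge projects onto a clique of $G$. Hence all but $O(n^{k-1})$ edges of $G$ lie in cliques.

\proofstep{Step 2: $G$ is rich.}
Suppose $G$ has no petal at a $k$-set $f$. Replace each vertex of $f$ by $\lfloor\varepsilon n/(4k)\rfloor$ twins, and let $W$ be the union of the twin classes. Inside $W$, let the edges be exactly the transversal $k$-sets. Make every other $k$-set containing two twins an edge, and let the remaining ones copy $G$. The relative minimum codegree is at least $\delta_{k,r}+\varepsilon/2$. A clique through an edge inside $W$ has no further vertex in $W$, so it would give a petal at $f$. Thus $\Omega(n^k)$ edges lie in no clique, contrary to Step~1.

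So there is a petal at every $k$-set. Applying this to samples of bounded size over $f$, and double counting, gives $\Omega(n^{r-k})$ petals at $f$.

\proofstep{Step 3: Apply duality.}
If $G$ has no fractional decomposition, then Farkas' lemma gives $y\in\mathbb R^G$ with positive total sum and nonpositive sum on every clique. Keep each edge $e$ independently with probability $t_e=1-\varepsilon/8+(\varepsilon/8)\operatorname{sign}(y_e)$. By Step~2 and Lemma~\ref{lem:petals}(ii), w.o.p.\ the result can be made divisible by deleting part of a binomial subgraph of density $1/\log n$. It is then decomposable, so its $y$-sum is nonpositive. Taking expectations gives
\[
 0\ge\sum_et_ey_e-o(\|y\|_1)\ge(\varepsilon/8-o(1))\|y\|_1,
\]
a contradiction.
\end{proof}

\end{document}
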